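# HITTING PROPERTIES OF PARABOLIC S.P.D.E.'S WITH REFLECTION AND CORRELATED NOISE

Claude

*Autonomous unpublished manuscript*

We determine the maximal number of simultaneous zeros of the stochastic heat equation with reflection or with critical repulsion from $0$. The space dimension $d$ is arbitrary, the noise has any correlation exponent $\beta\in(0,2)$, and the wall may move roughly. The answer depends on a single lower-tail exponent, and all borderline cases are settled. For reflection, the maximal number is $\lceil 4/\beta\rceil-1$ if $d=1$ and is infinite if $d\ge2$. For white noise, the theorem reduces to the conjectures of Dalang, Mueller and Zambotti. The hitting estimates use no invariant measure.

**1. Introduction.** This paper concerns the nonnegative solution of

$$\frac{\partial u}{\partial t}=\frac12\Delta u+\frac{c}{u^{p}}+\dot W+\eta,\qquad t>0,\quad x\in D:=(0,1)^d,\tag{1.1}$$

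with zero boundary values. Here $c\ge0$, and $\eta$ is a nonnegative measure carried by $\{u=0\}$. The Gaussian noise $\dot W$ is white in time and has spatial spectral density $|w|^{\beta-d}$, with $0<\beta<2$. For $\beta<d$ its spatial covariance is a multiple of $|x-y|^{-\beta}$, and for $d=\beta=1$ it is space–time white noise. We put

$$H:=1-\frac\beta2,\qquad p:=\frac2H-1=\frac{2+\beta}{2-\beta}.$$

The number $H$ is the spatial regularity of the linear equation, and $p$ is the power that makes (1.1) scale invariant. Our object is

$$\zeta:=\sup_{t>0}|\{x\in D:u_t(x)=0\}|.$$

For white noise we have $p=3$, and the equation was introduced by Nualart and Pardoux [11] for $c=0$ and by Zambotti [14] for $c>0$. Mueller [8] and Mueller and Pardoux [9] had found that the power $3$ is critical for hitting zero. Write $c=(\delta-1)(\delta-3)/8$ with $\delta\ge3$. Dalang, Mueller and Zambotti [3] proved that $\zeta\le4/(\delta-2)$. They also proved that one zero occurs with positive probability if $\delta\le5$, and three simultaneous zeros if $\delta=3$. They conjectured that $k$ simultaneous zeros occur exactly when $k(\delta-2)<4$. For reflection, their bounds three and four are still the ones quoted in [4].

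The proofs in [3] rely on the invariant law of the Bessel bridge, on Dirichlet forms, and on the Gaussian string of Mueller and Tribe [10]. For correlated noise no explicit invariant law is available. Moreover, the noises in two distant regions cannot be made independent by an equivalent change of measure.

We prove that for all $d,\beta,c$ there is an exponent $\delta$ such that

$$\zeta=\sup\{k\ge0:\ k(H\delta-d)<2\}\qquad\text{a.s.}\tag{1.2}$$

It equals $p$ for reflection, and it equals the Bessel dimension for white noise. In the remaining cases we establish its qualitative properties but do not obtain a closed formula. Formula (1.2) persists above any moving wall of parabolic Hölder exponent greater than $H$.

Several ideas come from other settings. Reading a lower-tail exponent from the growth of a mean goes back to Molchan [7]. Cameron–Martin shifts were used for moving boundaries by Aurzada and Dereich [1]. Estimates up to constants by sub- and supermultiplicativity are familiar from Lawler's work [6]. In the borderline case we use the classical comparison of a first hitting time with the subsequent occupation measure; see [5].

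The results are stated in Section 2, and Section 3 contains the comparison arguments. Sections 4 and 5 estimate the probability that the solution is small at one point and at several points. Section 6 treats the zeros of the equation on $\mathbb R^d$. Sections 7 and 8 complete the proofs.

**2. Main results.** Let $\mathcal L=\partial_t-\frac12\Delta$. Let $G_t$ and $P_t$ be the heat kernel and semigroup on $\mathbb R^d$, and put $\|(t,x)\|=|t|^{1/2}+|x|$. Let $\xi$ be a space–time white noise with augmented filtration $(\mathcal F_t)$. We set $\dot W=(-\Delta)^{(\beta-d)/4}\xi$ and

$$v_t(x)=\int_0^t\!\!\int_{\mathbb R^d}K_{t-s}(x-y)\,\xi(ds,dy),\qquad K_t=(-\Delta)^{(\beta-d)/4}G_t ,$$

so that $\mathcal Lv=\dot W$. Fix $\gamma\in(H,1)$ and a deterministic function $\psi$ on $\mathbb R_+\times\mathbb R^d$ with

$$|\psi(z)-\psi(z')|\le[\psi]\,\|z-z'\|^\gamma,\qquad[\psi]<\infty.\tag{2.1}$$

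Let $\bar u\ge0$ be continuous on $\bar D$ and zero on $\partial D$. We denote by $u^D$ the continuous nonnegative solution of

$$\mathcal L(u^D-v-\psi)=c\,(u^D)^{-p}+\eta,\qquad u^D_0=\bar u,\qquad u^D_t|_{\partial D}=0.\tag{2.2}$$

The equation is meant in distributions. The drift is locally integrable, and is $0$ if $c=0$. The measure $\eta\ge0$ is Radon and is carried by $\{u^D=0\}$. Existence and uniqueness are proved in Section 3.

The case $\psi=0$ is (1.1). In general, $u^D$ is the height of the solution above the moving wall $-\psi$. For white noise and $\psi=0$, uniqueness shows that $u^D$ is the process studied in [3]. Set

$$\mathcal Z=\{(t,x)\in(0,\infty)\times D:u^D_t(x)=0\},\qquad \mathcal T_k=\{t>0:u^D_t\text{ has at least $k$ zeros in }D\}.$$

THEOREM 2.1. *There is an exponent $\delta=\delta(d,\beta,c)$ such that, for all $\bar u$, $\psi$ and $k\ge1$, the following statements hold almost surely.*

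(a) *If $k(H\delta-d)\ge2$, then $\mathcal T_k=\varnothing$.*

(b) *If $k(H\delta-d)<2$, then $\mathcal T_k$ is unbounded and has Hausdorff dimension $1-\frac k2(H\delta-d)^+$.*

(c) *If $H\delta<d+2$, then $\mathcal Z$ has Hausdorff dimension $d+2-H\delta$ with respect to $\|\cdot\|$.*

(d) *If $\delta>p$, then $\eta=0$.*

*In case* (b), *$\mathcal T_k$ meets $(0,1)$ with positive probability.*

THEOREM 2.2. *Let $U$ be the value at $(1,0)$ of the solution of* (1.1) *on $\mathbb R^d$ started from $0$.*

(a) *We have $\mathbb P(U\le\epsilon)\asymp\epsilon^\delta$ for $0<\epsilon\le1$.*

(b) *The map $c\mapsto\delta$ is an increasing homeomorphism of $[0,\infty)$ onto $[p,\infty)$, and $\delta$ is a convex function of $c^{H/2}$. In particular, $\delta=p$ for $c=0$.*

(c) *If $d=\beta=1$, then $\delta=2+\sqrt{1+8c}$.*

For reflection we thus have $H\delta=1+\beta/2$. The contact set then has dimension $d+H$, and a.s.

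$$\zeta=\lceil4/\beta\rceil-1\quad\text{if }d=1,\qquad\qquad\zeta=\infty\quad\text{if }d\ge2.$$

For every $d$ and $\beta$ there is a constant $c_*\in(0,\infty)$ such that zero is hit if and only if $c<c_*$. For white noise, $\zeta$ equals $3,2,1,0$ when $\delta$ lies in $[3,\frac{10}3)$, $[\frac{10}3,4)$, $[4,6)$, $[6,\infty)$, respectively. This contains Theorems 2.1 and 2.2 of [3] and both conjectures made there.

The critical power of [8, 9] also extends.

COROLLARY 2.3. *Replace the drift in* (2.2) *by $c\,(u^D)^{-\alpha}$, with $c,\alpha>0$. If $\alpha>p$, then $\mathcal Z=\varnothing$ a.s. If $\alpha<p$, then Theorem 2.1*(a)–(c) *hold with $\delta=p$.*

The threshold $H$ for the regularity of the wall cannot be lowered. Take $\psi=Av'$, where $v'$ is an independent copy of $v$. This wall is locally Hölder continuous of every order below $H$. Dividing (2.2) by $\sqrt{1+A^2}$ gives (1.1) with $c(1+A^2)^{-1/H}$ in place of $c$. So for any $c$, zeros appear when $A$ is large.

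Below, constants may depend on $d,\beta,c,\gamma$, on an upper bound for $[\psi]$, and on the number of points involved.

**3. Comparison and scaling.** We work on a bounded time interval, in $D$ or in $\mathbb R^d$, with continuous functions of polynomial growth. Let $b:[0,\infty)\to[0,\infty]$ be continuous, nonincreasing, and Lipschitz away from $0$. A function $u\ge0$ is a *supersolution with forcing $f$* if $\mathcal L(u-f)\ge b(u)$. It is a *solution* if equality also holds on the open set $\{u>0\}$. Only $\mathcal Lf$ matters in these definitions.

LEMMA 3.1. *Let $u$ be a solution with forcing $f$, and $u'$ a supersolution with forcing $f'$. Let $\theta\ge0$ satisfy $\mathcal L(\theta+f'-f)\ge0$. If $u\le u'+\theta$ on the parabolic boundary, then $u\le u'+\theta$ everywhere.*

PROOF. On the open set where $u-u'-\theta>0$, we have $u>u'\ge0$. Hence $\mathcal L(u-u'-\theta)\le b(u)-b(u')\le0$ there. By the maximum principle, this set is empty. $\square$

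LEMMA 3.2. *For every forcing $f$ and initial value $g\ge0$, there is a unique solution in $\mathbb R^d$. The same is true in $D$ with zero lateral values, provided $g|_{\partial D}=0$.*

PROOF. Uniqueness follows from Lemma 3.1. For existence we penalize, as in [11]. Let $b_n(y)=b(y^++1/n)+ny^-$, and let $u_n$ solve $\mathcal L(u_n-f)=b_n(u_n)$ with the given data. It exists by Picard iteration, and the argument of Lemma 3.1 applies to this equation.

Choose a caloric function $\Gamma\ge1$ of polynomial growth with $f/\Gamma\to0$ at infinity. If $f'\in C_c^\infty$ and $|f-f'|\le\epsilon\Gamma$, then comparison with $\theta=\epsilon\Gamma+f'-f$ gives

$$u_n[f]\ge u_n[f']-2\epsilon\Gamma\ge-\|\mathcal Lf'\|_\infty/n-2\epsilon\Gamma .$$

Hence $\epsilon_n:=\sup u_n^-/\Gamma\to0$. For $m\ge n$ we have $b_n\le b_m$ and $b_m(u_n+\epsilon_n\Gamma+1/n)\le b_n(u_n)$. Therefore

$$u_n\le u_m\le u_n+\epsilon_n\Gamma+1/n .$$

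So $u_n$ converges locally uniformly to some $u\ge0$. By Fatou's lemma $u$ is a supersolution, and the equation passes to the limit on $\{u>0\}$. $\square$

From now until the end of Section 6, we work in $\mathbb R^d$ with $b(y)=cy^{-p}$. For $t\ge s$, put $f^s_t=f_t-P_{t-s}f_s$. Let $u^s$ be the solution with forcing $f$ started from $0$ at time $s$; it is a measurable function of $f^s$. By Lemma 3.1 and the maximum principle, every solution $u$ with forcing $f$ satisfies

$$\max\big(u^s_t,\ P_{t-s}u_s+f^s_t\big)\le u_t\le P_{t-s}u_s+u^s_t.\tag{3.1}$$

The solution with no forcing is a multiple of $(t-s)^{H/2}$. So if $|f^s|\le\Gamma$ with $\Gamma$ caloric, the choice $\theta=\Gamma+f^s$ gives

$$u^s\le2\Gamma+C(t-s)^{H/2}.\tag{3.2}$$

Since $Hp=2-H$, the equation is invariant when the scaling

$$u\mapsto r^{-H}u(s+r^2t,\,y+rx)$$

is applied to both $u$ and $f$. This scaling maps $v^s$ to a copy of $v$ independent of $\mathcal F_s$. For $r\le1$ it does not increase $[\psi]$.

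We use the following standard estimates. We have $\|K_t\|_2^2=Ct^{H-1}$ and $\|v(z)-v(z')\|_{L^2(\mathbb P)}\le C\|z-z'\|^H$. Also, $\widehat K_t$ is a symbol of order $(\beta-d)/2>-d$, uniformly in $t$, so

$$|K_t(x)|+|\nabla K_t(x)|+|\partial_tK_t(x)|\le C|x|^{-(d+\beta)/2},\qquad|x|\ge1,\ t>0.\tag{3.3}$$

For $f=v+\psi$ and $\rho\le1$, define

$$N_\rho(s,y)=1+\rho^{-H}\sup_{s\le t\le s+3\rho^2,\ x\in\mathbb R^d}\frac{|f^s_t(x)|+u^s_t(x)}{1+|x-y|^2/\rho^2}.\tag{3.4}$$

This variable is independent of $\mathcal F_s$. Each of its moments is bounded uniformly in $\rho,s,y$. This follows from scaling, Gaussian bounds for $v$, and (3.2) applied with a multiple of the caloric function $\Gamma_0=1+|x|^2+d\,t$.

Let $S=[0,1]\times\mathbb R^d$, $o=(1,0)$ and $t_j=1-4^{-j}$. Write $\mathcal U(f)$ for the value at $o$ of the solution with forcing $f$ started from $0$ at time $0$. For $\phi\in L^2(S)$ and $\kappa>0$, put

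$$[\phi]_\kappa=\sup_{j\ge0}2^{\kappa j}\|\phi\,\mathbf 1_{\{t\ge t_j\}}\|_2 .$$

Fix a smooth function $\chi:S\to[0,1]$ that equals $1$ near $o$ and is supported in $\{t\ge\frac12,|x|\le1\}$. Define the barrier

$$\Phi=\chi\,(1-t+|x|^2)^{\gamma/2}+(1-\chi)\Gamma_0 .$$

Then $\Phi(z)\asymp\|z-o\|^\gamma+|x|^2$ on $S$. The next lemma will reduce every perturbation to a shift of the noise in one direction.

LEMMA 3.3. (i) *If $f-f(o)\le f'-f'(o)$ on $S$, then $\mathcal U(f')\le\mathcal U(f)$.*

(ii) *The solution $u$ with forcing $f$ and initial value $g$ satisfies*

$$\mathcal U(f)\le u(o)\le\mathcal U\big(f-C\,P_2g(0)\,\Phi\big).$$

(iii) *The function $\phi_0=(-\Delta)^{(d-\beta)/4}\mathcal L\Phi$ satisfies $[\phi_0]_{\gamma-H}<\infty$. Replacing $\xi$ by $\xi+\lambda\phi_0$ turns $\mathcal U(v)$ into $\mathcal U(v+\lambda\Phi)$.*

PROOF. For (i), use Lemma 3.1 with $\theta=f'-f-(f'-f)(o)$.

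For (ii), the lower bound is in (3.1). Let $h_t=P_tg$. Lemma 3.1 with $\theta=(1-\chi)h$ gives $u(o)\le\mathcal U(f+\chi h)$. On the support of $\chi$, the function $h$ and its first derivatives are bounded by $CP_2g(0)$. Hence $|\chi h-(\chi h)(o)|\le CP_2g(0)\Phi$, and (i) applies.

For (iii), note that $\mathcal L\Phi$ has compact support, because $\Gamma_0$ is caloric. A dyadic partition of unity around $o$ gives

$$\mathcal L\Phi=\sum_{l\ge0}2^{-l(\gamma-H)}\,2^{l(2-H)}g_l\big(4^l(1-t),2^lx\big),$$

where the $g_l$ have a common compact support and uniformly bounded derivatives. The rescaling $g\mapsto2^{l(2-H)}g(4^l\cdot,2^l\cdot)$ preserves $\|(-\Delta)^{(d-\beta)/4}g\|_2$. This norm is finite for each $g_l$, since $d-\beta>-d$. Therefore

$$\|\phi_0\mathbf 1_{\{t\ge t_j\}}\|_2\le C\sum_l2^{-l(\gamma-H)}\min(1,2^{l-j})\le C2^{-j(\gamma-H)}.$$

Finally, the shift adds $\lambda\mathcal L\Phi$ to $\mathcal Lv$. $\square$

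**4. The lower tail at one point.** We first show that Wiener integrals keep Gaussian tails on suitable rare events. The white noise in the next lemma may be vector valued.

LEMMA 4.1. *Suppose that $\mathbb P(A\mid\mathcal F_{t_j})\le\Pi e^{Lj}$ a.s. for all $j\ge1$, with constants $\Pi,L\ge0$. Then*

$$\mathbb E\Big[\mathbf 1_A\exp\frac{\xi(\phi)^2}{C_\kappa[\phi]_\kappa^2}\Big]\le2\Pi e^{C_\kappa L},$$

*where $C_\kappa$ depends only on $\kappa$.*

PROOF. Splitting time at the points $t_j$, write $\xi(\phi)=\sum_{j\ge0}\sigma_jY_j$. Here $Y_j$ is standard normal and $\mathcal F_{t_{j+1}}$-measurable, and $0\le\sigma_j\le2^{-\kappa j}[\phi]_\kappa$. The weights $\theta_j=(1-2^{-\kappa})2^{-\kappa j}$ sum to $1$, so

$$\xi(\phi)^2\le(1-2^{-\kappa})^{-2}[\phi]_\kappa^2\sum_j\theta_jY_j^2 .$$

By Hölder's inequality,

$$\mathbb E\big[\mathbf 1_Ae^{\sum\theta_jY_j^2/4}\big]\le\prod_j\mathbb E\big[\mathbf 1_Ae^{Y_j^2/4}\big]^{\theta_j}\le\prod_j\big(\sqrt2\,\Pi e^{L(j+1)}\big)^{\theta_j}.\qquad\square$$

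In the rest of this section, $u$ has forcing $v$ and $u_0=0$. Thus $U=u(o)=\mathcal U(v)$. Put $q(\epsilon)=\mathbb P(U\le\epsilon)$.

PROPOSITION 4.2. *There is $\delta\ge p$ such that $q(\epsilon)\asymp\epsilon^\delta$ on $(0,1]$. If $c>0$, then $\delta>p$. Moreover, for all $\epsilon>0$ and $\lambda\in\mathbb R$,*

$$C^{-1}e^{-C\lambda^2}q(\epsilon)\le\mathbb P\big(\mathcal U(v+\lambda\Phi)\le\epsilon\big)\le Ce^{C\lambda^2}q(\epsilon).\tag{4.1}$$

PROOF. By (3.1) and scaling,

$$\mathbb P(U\le\epsilon\mid\mathcal F_{t_j})\le q(2^{jH}\epsilon).\tag{4.2}$$

By Lemma 3.3(iii) and the Cameron–Martin formula,

$$\mathbb P\big(\mathcal U(v+\lambda\Phi)\le\epsilon\big)=\mathbb E\big[\mathbf 1_{\{U\le\epsilon\}}e^{\lambda\xi(\phi_0)-\lambda^2\|\phi_0\|_2^2/2}\big].\tag{4.3}$$

*Step 1: doubling.* Choose $\epsilon_0$ with $q(\epsilon_0)\ge\frac12$. For $n\in\mathbb Z$, put $\epsilon_n=2^{-nH}\epsilon_0$ and $q_n=q(\epsilon_n)$. We claim that, for $L\ge1$ large enough, $q_{n-1}\le e^Lq_n$ for all $n$. This is clear for $n\le0$.

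Suppose it holds for all indices up to $n$. By (4.2), Lemma 4.1 applies to $A=\{U\le\epsilon_n\}$ with $\Pi=q_n$. It gives $\mathbb E[\,|\xi(\phi_0)|\mid A]\le C\sqrt L$, with $C$ independent of $L$ and $n$. Jensen's inequality in (4.3) then yields

$$\mathbb P\big(\mathcal U(v+\lambda\Phi)\le\epsilon_n\big)\ge q_n\exp\big(-C|\lambda|\sqrt L-C\lambda^2\big).\tag{4.4}$$

Choose $a$ with $\mathbb P(P_2u_3(0)\le a)\ge\frac12$. The variable $u_4(0)$ has the law of $2^HU$. Condition on $\mathcal F_3$ and apply Lemma 3.3(ii):

$$q_{n+1}=\mathbb P(u_4(0)\le\epsilon_n)\ge\tfrac12\,\mathbb P\big(\mathcal U(v-Ca\Phi)\le\epsilon_n\big)\ge e^{-C'\sqrt L}q_n .$$

Since $C'$ does not depend on $L$ or $n$, the induction closes for $L\ge C'^2$.

It follows that $q>0$ and

$$q(a\epsilon)\le Ca^Cq(\epsilon),\qquad a\ge1,\ \epsilon>0.\tag{4.5}$$

Lemma 4.1 now applies to $\{U\le\epsilon\}$ for every $\epsilon$, with $\Pi=Cq(\epsilon)$ and a fixed $L$. Together with (4.3), it gives both bounds in (4.1). The kernel of $v(o)$ has finite norm $[\cdot]_H$, so we also get, for every $n$,

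$$\mathbb E\big[\mathbf 1_{\{U\le\epsilon\}}(1+|v(o)|)^n\big]\le C_nq(\epsilon).\tag{4.6}$$

*Step 2: multiplicativity.* Let $r\le\frac12$, $s=1-r^2$ and $M=P_{r^2}u_s(0)$. Put $U'=r^{-H}u^s(o)$ and $V'=r^{-H}v^s(o)$. The pair $(U',V')$ is independent of $M$ and has the law of $(U,v(o))$. By (3.1),

$$\max(r^HU',\,M+r^HV')\le U\le M+r^HU'.\tag{4.7}$$

The upper bound and (4.5) give, for $a\ge1$,

$$\mathbb P(M\le ar^H)\le2q\big((a+\epsilon_0)r^H\big)\le Ca^Cq(r^H).\tag{4.8}$$

Let $\epsilon\le1$. If $U\le\epsilon r^H$, then $U'\le\epsilon$ and $M\le(1+|V'|)r^H$. Hence (4.8) and (4.6) give

$$q(\epsilon r^H)\le Cq(\epsilon)q(r^H).$$

In the same way,

$$q(r^H)\le\mathbb P(M\le ar^H)+Cq(r^H)\,\mathbb E\big[(1+|V'|)^C\mathbf 1_{\{1+|V'|>a\}}\big].$$

So there is $a_0$, independent of $r$, such that

$$\mathbb P(M\le a_0r^H)\ge\tfrac12q(r^H).\tag{4.9}$$

On this event, apply Lemma 3.3(ii) and (4.1), rescaled to the time interval $[s,s+r^2/2]$. We obtain

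$$\mathbb P\big(u_{1-r^2/2}(0)\le\epsilon r^H\big)\ge C^{-1}q(\epsilon)q(r^H).$$

By scaling and (4.5), the left side is at most $Cq(\epsilon r^H)$.

Thus $q(\epsilon\epsilon')\asymp q(\epsilon)q(\epsilon')$ for $\epsilon,\epsilon'\le1$; the range $\epsilon'>2^{-H}$ is covered by (4.5). Applying Fekete's lemma to both inequalities gives $q(\epsilon)\asymp\epsilon^\delta$ for some finite $\delta\ge0$.

*Step 3: the bound $\delta\ge p$.* Let $\Delta_r=U-M-r^HV'$. By (4.7) and $U\ge0$, we have $\Delta_r\ge(M+r^HV')^-$. By translation invariance and scaling, $\mathbb EM=(1-r^2)^{H/2}\mathbb EU$. Hence $\mathbb E\Delta_r\le Cr^2$.

On the other hand, $\Delta_r\ge r^H$ when $M\le a_0r^H$ and $V'\le-a_0-1$. By (4.9), $r^{H+H\delta}\le Cr^2$ for all small $r$. This means that $\delta\ge p$.

If $c>0$, test $\mathcal L(u-v)\ge cu^{-p}$ against a nonnegative test function and take expectations. By scaling, this shows that $\mathbb EU^{-p}<\infty$. Since $q(\epsilon)\asymp\epsilon^\delta$, we must have $\delta>p$. $\square$

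**5. The lower tail at several points.** In this section and the next, the forcing is $f=v+\psi$.

PROPOSITION 5.1. *Let $m\ge1$ and $a\ge1$. There are $R$ and $C$ with the following property. Let $x_1,\dots,x_m$ have mutual distances at least $R$, and let $u$ be the solution with deterministic initial value $g$. If $P_2g(x_i)\le a$ for all $i$, then*

$$C^{-1}\epsilon^{m\delta}\le\mathbb P\big(u_1(x_i)\le\epsilon\text{ for all }i\big)\le C\epsilon^{m\delta},\qquad0<\epsilon\le1.$$

PROOF. *Step 1: independent copies.* Let $B_i$ be the open ball with center $x_i$ and radius $R/2$, where $R\ge8$. Take further independent white noises $\xi_i'$, and include them in the filtration. The noises $\xi_i=\mathbf 1_{B_i}\xi+\mathbf 1_{B_i^c}\xi_i'$ are independent white noises. Let $v^{(i)}$ be the stochastic convolution of $\xi_i$, translated so that $x_i$ becomes the origin. Put

$$E_i(t,x)=v_t(x_i+x)-v^{(i)}_t(x),\qquad\Lambda=\max_i\sup_{z\in S\setminus\{o\}}\frac{|E_i(z)-E_i(o)|}{\Phi(z)}.$$

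By (2.1) and Lemma 3.3(i),(ii), there is $\lambda_0$, independent of $R$, such that

$$\mathcal U\big(v^{(i)}+(\lambda_0+\Lambda)\Phi\big)\le u_1(x_i)\le\mathcal U\big(v^{(i)}-(\lambda_0+\Lambda)\Phi\big).\tag{5.1}$$

Let $A_\lambda=\{\mathcal U(v^{(i)}+\lambda\Phi)\le\epsilon\text{ for all }i\}$. By independence and (4.1),

$$\mathbb P(A_\lambda)\ge C^{-1}e^{-C\lambda^2}\epsilon^{m\delta}.$$

Now restart at time $t_j$ and rescale. The barrier becomes $2^{jH}\Phi(1-4^{-j}(1-t),2^{-j}x)$, which lies between $0$ and $C\Phi$. So (3.1), Lemma 3.3(i) and (4.1) give

$$\mathbb P(A_\lambda\mid\mathcal F_{t_j})\le Ce^{C\lambda^2}\epsilon^{m\delta}\,2^{jmH\delta}.\tag{5.2}$$

*Step 2: the remainder is small on $A_\lambda$.* We claim that there are numbers $\sigma_R$, tending to $0$ as $R\to\infty$, such that

$$\mathbb P(A_\lambda,\ \Lambda\ge n)\le Ce^{C\lambda^2}\epsilon^{m\delta}e^{-n^2/\sigma_R^2},\qquad n\ge0,\tag{5.3}$$

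with $C$ independent of $R$.

Let $X=\xi(\phi)$ be a value or an increment of $E_i$, where $\xi$ now stands for the vector of all the noises. Its kernel satisfies

$$\|\phi\mathbf 1_{\{t\ge t_j\}}\|_2\le\min(\|\phi\|_2,\,C2^{-jH}).$$

Fix $\gamma'\in(\gamma,1)$ and $\kappa=H(1-\gamma')$. Then $[\phi]_\kappa\le C\|\phi\|_2^{\gamma'}$.

Let $\mathbb Q=\mathbf 1_{A_\lambda}\mathbb P/(Ce^{C\lambda^2}\epsilon^{m\delta})$, and let $\|\cdot\|_*$ be the Orlicz norm for the function $e^{y^2}-1$ under $\mathbb Q$. By (5.2) and Lemma 4.1, for a suitable $C$ the measure $\mathbb Q$ has mass at most $1$, and

$$\|X\|_*\le C\|X\|_{L^2(\mathbb P)}^{\gamma'}.$$

Everywhere on $S$, the $L^2(\mathbb P)$ norms of $E_i(z)$ and $E_i(z)-E_i(z')$ are at most $C$ and $C\|z-z'\|^H$, respectively. The field $E_i$ involves only the noise outside $B_i$. So by (3.3), for $|x|,|x'|\le R/4$ these bounds improve to $CR^{-\beta/2}$ and $CR^{-\beta/2}\|z-z'\|$.

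We apply dyadic chaining under $\mathbb Q$, with the maximal inequality ([12], Lemma 2.2.2)

$$\big\|\max_{l\le N}|X_l|\big\|_*\le C\sqrt{\log(N+1)}\,\max_l\|X_l\|_* .$$

It gives two bounds. First, the $\gamma$-Hölder seminorm of $E_i$ on $\{|x|\le1\}$ has norm at most $CR^{-\beta\gamma'/2}$. Second, $\sup_{|x|\le2^l}|E_i|$ has norm at most $C\sqrt{l+1}$, with an extra factor $R^{-\beta\gamma'/2}$ if $2^l\le R/4$. Since $\Phi\asymp\|z-o\|^\gamma+|x|^2$, summing the second bound with weights $4^{-l}$ gives

$$\|\Lambda\|_*\le\sigma_R:=C\big(R^{-\beta\gamma'/2}+R^{-1}\big).$$

This proves (5.3).

*Step 3: conclusion.* By (5.1) and Lemma 3.3(i), the probability in the proposition lies between

$$\mathbb P(A_{-\lambda_0-1})-\mathbb P(A_{-\lambda_0-1},\Lambda>1)\qquad\text{and}\qquad\sum_{n\ge0}\mathbb P(A_{\lambda_0+n+1},\ \Lambda\ge n).$$

For $R$ large, (5.3) shows that both are of order $\epsilon^{m\delta}$. $\square$

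From now on, $u$ is the solution with $u_0=0$. For a finite set $Y$, put

$$Q_t(Y,\epsilon)=\mathbb P(u_t\le\epsilon\text{ on }Y).$$

COROLLARY 5.2. *Let $r\le1$, $t=s+r^2$ and $|Y|=m$.*

(i) *Suppose the points of $Y$ have mutual distances at least $r$. Then for all $\epsilon>0$, $h\ge0$, $y\in\mathbb R^d$ and $n\ge0$,*

$$\mathbb E\big[\mathbf 1_{\{u^s_t\le\epsilon\text{ on }Y\}}\big(1+r^{-H}|P_hf^s_t(y)|\big)^n\big]\le C_n\min(1,\epsilon r^{-H})^{m\delta}.$$

(ii) *Suppose the mutual distances are at least $R(a)r$, and $\epsilon\le r^H$. On the event that $P_{2r^2}u_s\le ar^H$ on $Y$,*

$$\mathbb P(u_t\le\epsilon\text{ on }Y\mid\mathcal F_s)\ge C(a)^{-1}(\epsilon r^{-H})^{m\delta}.$$

*Here $s$ may be a bounded stopping time, and $Y$ may be $\mathcal F_s$-measurable.*

(iii) *For $\theta\ge r^H$, we have $\mathbb P(P_{r^2}u_s\le\theta\text{ on }Y)\le2Q_t(Y,C\theta)$.*

PROOF. For (i) with $n=0$, restart at time $t-r^2/R^2$, rescale, and use Proposition 5.1. For general $n$, rescale to $s=0$ and $r=1$. The case $n=0$, applied after time $t_j$, shows that the event satisfies the hypothesis of Lemma 4.1 with $\Pi=C\min(1,\epsilon)^{m\delta}$. The kernel of $P_hv_1(y)$ has bounded norm $[\cdot]_H$, and $\psi^0_1$ is bounded. This gives (i).

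Part (ii) is Proposition 5.1 rescaled, together with the strong Markov property of the noise.

Part (iii) follows from the upper bound in (3.1). Indeed, $u^s_t$ is independent of $\mathcal F_s$ and has mean at most $Cr^H$. $\square$

A *block* is a set $\mathcal K=J\times B_1\times\dots\times B_k$ with the following properties for some $r_0\le1$:

- $J\subset[2r_0^2,\infty)$ is a compact interval of length $r_0^2$;
- the $B_i$ are closed balls of diameter $r_0$, at mutual distances at least $r_0$.

Constants may now also depend on the block. By (3.1) and Corollary 5.2(i),

$$Q_t(\{x_1,\dots,x_k\},\epsilon)\le C\epsilon^{k\delta},\qquad\epsilon>0,\tag{5.4}$$

uniformly for $(t,x_1,\dots,x_k)$ in a neighborhood of $\mathcal K$.

LEMMA 5.3. *If $(t,x_1,\dots,x_k)$ and $(t',x_1',\dots,x_k')$ lie in $\mathcal K$ and $t<t'$, then*

$$\mathbb P\big(u_t(x_i)\le\epsilon,\ u_{t'}(x_i')\le\epsilon\text{ for all }i\big)\le C\epsilon^{2k\delta}\prod_{i=1}^k\|(t-t',x_i-x_i')\|^{-H\delta}.$$

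PROOF. For $I\subset\{i:x_i\ne x_i'\}$, put

$$Y_I=\{x_1,\dots,x_k\}\cup\{x_i':i\in I\},\qquad\Pi_I=\prod_{i\in I}|x_i-x_i'|^{-H\delta}.$$

*Step 1: equal times.* We show by induction on $|I|$ that

$$Q_t(Y_I,\epsilon)\le C\epsilon^{(k+|I|)\delta}\,\Pi_I\qquad\text{for all }\epsilon>0.\tag{5.5}$$

The case $I=\varnothing$ is (5.4). Otherwise, let $j\in I$ minimize $r=|x_j-x_j'|$, and put $I'=I\setminus\{j\}$. If $\epsilon\ge r^H$, it suffices to drop the point $x_j'$.

If $\epsilon<r^H$, set $s=t-r^2$ and $N=1+r^{-H}\sum_{y\in Y_I}|f^s_t(y)|$. By (3.1), the event implies that $u^s_t\le\epsilon$ on $Y_I$ and $P_{r^2}u_s\le Nr^H$ on $Y_{I'}$. Condition on the noise after time $s$. Use Corollary 5.2(iii) and the induction hypothesis, and then Corollary 5.2(i):

$$Q_t(Y_I,\epsilon)\le C\,\Pi_{I'}\,\mathbb E\big[\mathbf 1_{\{u^s_t\le\epsilon\text{ on }Y_I\}}(Nr^H)^{(k+|I'|)\delta}\big]\le C\,\Pi_{I'}\,\epsilon^{(k+|I|)\delta}r^{-H\delta}.$$

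This is (5.5).

*Step 2: different times.* Now put $r^2=t'-t$, $s=t-r^2$, $\theta=\max(\epsilon,r^H)$ and $I=\{i:|x_i-x_i'|\ge r\}$. Let

$$N=1+r^{-H}\sum_i\big(|f^s_t(x_i)|+|P_{r^2}f^s_t(x_i')|\big),\qquad N'=1+r^{-H}\sum_i|f^t_{t'}(x_i')|.$$

We have $G_{r^2}\le2^{d/2}G_{2r^2}$ and $f^s_{t'}=P_{r^2}f^s_t+f^t_{t'}$. So by (3.1), the event in the lemma implies

$$u^s_t(x_i)\le\epsilon\ \text{ and }\ u^t_{t'}(x_i')\le\epsilon\ \text{ for all }i,\qquad P_{r^2}u_s\le CNN'\theta\ \text{ on }Y_I .$$

The objects $u_s$, $(u^s_t,N)$ and $(u^t_{t'},N')$ are independent. By Corollary 5.2(iii), (5.5), and two applications of Corollary 5.2(i), the probability is at most

$$C(\epsilon/\theta)^{2k\delta}\,\theta^{(k+|I|)\delta}\,\Pi_I\le C\epsilon^{2k\delta}\,r^{-(k-|I|)H\delta}\,\Pi_I.\qquad\square$$

**6. A variant on Theorem 2.1 in the whole space.** For a block $\mathcal K$, let $Z_{\mathcal K}$ be the set of $(t,x_1,\dots,x_k)\in\mathcal K$ such that $u_t(x_i)=0$ for all $i$. Let $T_{\mathcal K}$ be its projection on the time axis. We use the random measures

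$$\mu_\epsilon=\epsilon^{-k\delta}\,\mathbf 1_{\{u_t(x_i)\le\epsilon\text{ for all }i\}}\,dt\,dx_1\cdots dx_k .$$

PROPOSITION 6.1. *If $k(H\delta-d)\ge2$, then $Z_{\mathcal K}=\varnothing$ a.s. Otherwise, a.s. $\dim T_{\mathcal K}\le1-\frac k2(H\delta-d)^+$ and, for $k=1$, $\dim Z_{\mathcal K}\le d+2-H\delta$.*

PROOF. *Step 1: covering.* For small $\rho=2^{-j}$, cover $\mathcal K$ by at most $C\rho^{-2-kd}$ cells

$$[s+\rho^2,s+2\rho^2]\times\prod_i\bar B(y_i,\rho),\qquad y_i\in B_i .$$

To each cell attach the weight $N=\sum_iN_\rho(s,y_i)$, defined by (3.4). Suppose that the cell contains a point $(t,x_1,\dots,x_k)$ of $Z_{\mathcal K}$, and put $h=t-s\in[\rho^2,2\rho^2]$. By (3.1),

$$|P_\ell u_t(x_i)-P_{\ell+h}u_s(x_i)|\le CN\rho^H,\qquad0\le\ell\le4\rho^2.\tag{6.1}$$

Taking $\ell=0$ gives $P_hu_s(x_i)\le CN\rho^H$. Since $G_{\rho^2/2}(y_i-\cdot)\le CG_h(x_i-\cdot)$, we deduce that $P_{\rho^2/2}u_s(y_i)\le CN\rho^H$ for all $i$.

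The weight $N$ is independent of $u_s$. So Corollary 5.2(iii) and (5.4) give

$$\mathbb E[N;\text{ the cell meets }Z_{\mathcal K}]\le C\rho^{kH\delta}.$$

Let $S_j$ be the total weight of the cells that meet $Z_{\mathcal K}$. Then

$$\mathbb ES_j\le C\,2^{j(2-k(H\delta-d))}.\tag{6.2}$$

Since $N\ge1$, this proves the dimension bounds, and it shows that $Z_{\mathcal K}=\varnothing$ a.s. if $k(H\delta-d)>2$. We assume from now on that $k(H\delta-d)=2$.

*Step 2: good scales.* Uniformly in $h\in[\rho^2,2\rho^2]$, we have the pointwise inequality

$$G_{\rho^2+h}\le CG_h+\tfrac14G_{4\rho^2+h}.$$

Combine it with (6.1) for $\ell=0,\rho^2,4\rho^2$. At every point of $Z_{\mathcal K}$ in the cell, we get

$$P_{\rho^2}u_t(x_i)\le\tfrac14P_{4\rho^2}u_t(x_i)+CN\rho^H .$$

Let $X_j$ be the supremum over $Z_{\mathcal K}$ of $\max_i2^{jH}P_{4^{-j}}u_t(x_i)$, with $X_j=0$ if $Z_{\mathcal K}$ is empty. Each $X_j$ is integrable, by (3.2). For large $j$,

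$$X_j\le\tfrac12X_{j-1}+CS_j .$$

By (6.2), $\sup_j\mathbb EX_j<\infty$. Hence $\liminf_jX_j<\infty$ a.s.

*Step 3: the first contact.* Let $\tau=\inf T_{\mathcal K}$, which is a stopping time. On $\{\tau<\infty\}$, choose $\mathcal F_\tau$-measurable zeros $x_i\in B_i$ of $u_\tau$. By Step 2, there is an $\mathcal F_\tau$-measurable integer $a$ such that infinitely many dyadic $\rho$ satisfy

$$P_{\rho^2}u_\tau(x_i)\le a\rho^H\qquad\text{for all }i .$$

For such a $\rho$, consider the points $(\tau+r^2,y_1,\dots,y_k)$ with $\rho^2/16\le r^2<\rho^2/4$ and $|y_i-x_i|\le\rho$. At these points,

$$P_{2r^2}u_\tau(y_i)\le CP_{\rho^2}u_\tau(x_i)\le Car^H .$$

So Corollary 5.2(ii) applies once $\rho$ is small in terms of $a$. For all small $\epsilon$, the conditional mean given $\mathcal F_\tau$ of the $\mu_\epsilon$-mass of this region is at least

$$C(a)^{-1}\rho^{2+kd-kH\delta}=C(a)^{-1}.$$

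These regions are disjoint. For small $\rho$ they lie in a fixed bounded neighborhood $\mathcal K'$ of $\mathcal K$ on which (5.4) holds. Thus, as $\epsilon\to0$,

$$\mathbb E[\mu_\epsilon(\mathcal K')\mid\mathcal F_\tau]\to\infty\qquad\text{a.s. on }\{\tau<\infty\}.$$

But $\mathbb E\mu_\epsilon(\mathcal K')\le C$ by (5.4). Fatou's lemma gives $\mathbb P(\tau<\infty)=0$. $\square$

PROPOSITION 6.2. *Suppose that $k(H\delta-d)<2$. There is a block $\mathcal K\subset(0,1)\times D^k$ such that, for every $0<\alpha<1-\frac k2(H\delta-d)^+$,*

$$\mathbb P(\dim T_{\mathcal K}\ge\alpha)\ge p_\alpha>0 .$$

*For $k=1$, the same holds for $\dim Z_{\mathcal K}$ and $0<\alpha<d+2-H\delta$. The block and $p_\alpha$ depend on $\psi$ only through an upper bound for $[\psi]$.*

PROOF. Fix distinct centers in $D$, and take $J=[2r_0^2,3r_0^2]$ with $r_0$ small. Corollary 5.2(ii) with $s=0$ gives $\mathbb E\mu_\epsilon(\mathcal K)\ge C^{-1}$ for small $\epsilon$. For $r\le1$,

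$$\int_{B_i}(r+|x-x'|)^{-H\delta}\,dx'\le Cr^{-(H\delta-d)^+}\log(2/r).$$

Therefore Lemma 5.3 yields

$$\sup_\epsilon\ \mathbb E\iint_{\mathcal K^2}|t-t'|^{-\alpha}\,d\mu_\epsilon\,d\mu_\epsilon<\infty .$$

In particular, $\mu_\epsilon(\mathcal K)$ is bounded in $L^2$. By the Paley–Zygmund and Markov inequalities, there are $p_\alpha>0$ and $C$ such that, for each small $\epsilon$, with probability at least $p_\alpha$ the mass $\mu_\epsilon(\mathcal K)$ is at least $C^{-1}$ and the energy above is at most $C$.

With probability at least $p_\alpha$, this happens for infinitely many $\epsilon=1/n$. A weak limit point of these measures is nonzero, is carried by $Z_{\mathcal K}$, and has finite energy. Frostman's lemma gives $\dim T_{\mathcal K}\ge\alpha$.

For $k=1$, repeat the argument with the kernel $\|z-z'\|^{-\alpha}$. $\square$

**7. Proof of Theorem 2.1.** We take $\delta$ from Proposition 4.2. Write $u^D[f]$ for the Dirichlet solution with forcing $f$ and initial value $\bar u$. Write $u[f]$ for the solution on $\mathbb R^d$ started from $0$.

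LEMMA 7.1. *Let $\chi\in C_c^\infty((0,T)\times D)$, $0\le\chi\le1$. On the set $\{\chi=1\}$,*

$$u^D[f-n\chi]\le u[f]\qquad\text{if }n\ge\|\bar u\|_\infty,\tag{7.1}$$

$$u[f-n\chi]\le u^D[f]\qquad\text{if $n$ is large enough, depending on $f$.}\tag{7.2}$$

PROOF. Inequality (7.1) is Lemma 3.1 in $D$ with $\theta=n(1-\chi)$.

For (7.2), let $e=e^{-d\pi^2t/2}\prod_i\sin(\pi x_i)$, which is caloric. Let $\sigma\in(0,1]$ be its minimum on the support of $\chi$. The function

$$\theta=n(1-\chi)+\tfrac n2(e-\sigma)$$

is nonnegative on $[0,T]\times\mathbb R^d$. So Lemma 3.1 gives $u[f-n\chi]\le u[f]+\theta$. On $[0,T]\times\partial D$, the right side equals $u[f]+n-n\sigma/2$, which is at most $n$ for large $n$. Now apply Lemma 3.1 in $D$ with $\theta=n(1-\chi)$. $\square$

Since $(-\Delta)^{(d-\beta)/4}\mathcal L\chi\in L^2$, the laws of $v-n\chi$ and $v$ are equivalent. Their densities with respect to each other have moments of all orders.

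*Upper bounds.* Countably many blocks in $(0,\infty)\times D^k$ cover all tuples $(t,x_1,\dots,x_k)$ with distinct $x_i$. For each block, choose $\chi=1$ on $J\times\bigcup_iB_i$. By (7.2), the zeros of $u^D$ in this set are zeros of $u[v+\psi-n\chi]$ for some integer $n$. Proposition 6.1 applies to each of these processes. This proves (a), and the upper bounds in (b) and (c).

*Lower bounds.* Take the block of Proposition 6.2, with $T=1$. Suppose that $\|\bar u\|_\infty\le n$. By (7.1) and the Cauchy–Schwarz inequality,

$$\mathbb P\big(\dim(\mathcal T_k\cap(0,1))\ge\alpha\big)\ge p_{\alpha,n}>0,\tag{7.3}$$

uniformly in $\bar u$ and in the time shifts of $\psi$. This proves the last assertion of the theorem.

Extend $u^D_j$ by zero outside $D$. Lemma 3.1 gives $u^D_{j+1}\le P_1u^D_j+u^j_{j+1}$ on $D$. Hence

$$\mathbb E\|u^D_{j+1}\|_\infty\le\|P_1\mathbf 1_D\|_\infty\,\mathbb E\|u^D_j\|_\infty+C .$$

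Since $\|P_1\mathbf 1_D\|_\infty<1$, these means are bounded. So $\liminf_j\|u^D_j\|_\infty<\infty$ a.s. By (7.3), the Markov property and the conditional Borel–Cantelli lemma, a.s. $\dim(\mathcal T_k\cap(j,j+1))\ge\alpha$ for infinitely many $j$. This completes (b). The same argument gives (c).

*The reflecting measure.* Fix a compact subset of $(0,\infty)\times D$ and a cell $[s+\rho^2,s+2\rho^2]\times\bar B(y,\rho)$ meeting it, with $\rho$ small and dyadic. Work on $[s,s+3\rho^2]\times\bar D$. Let $\ell$ solve $\mathcal L(\ell-f)=0$, and let $h$ solve $\mathcal Lh=0$, both with the parabolic boundary values of $u^D$.

The maximum principle and Lemma 3.1 give

$$\ell\le u^D\le h+u^s,\qquad|\ell-h|\le2\sup|f^s| .$$

Fix $\alpha>0$. By the moment bounds for (3.4) and the Borel–Cantelli lemma, a.s. for all small $\rho$ and all cells of the grid,

$$0\le u^D-\ell\le\rho^{H-\alpha}.$$

Testing $\mathcal L(u^D-\ell)\ge\eta$ against a cutoff at scale $\rho$ shows that each cell has $\eta$-mass at most $C\rho^{d+H-\alpha}$. Thus $\eta$ vanishes on every set of dimension less than $d+H$.

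If $\delta>p$, then $\mathcal Z$ is either empty or of dimension at most $d+2-H\delta<d+H$. Since $\mathcal Z$ carries $\eta$, this proves (d). $\square$

**8. Proofs of Theorem 2.2 and Corollary 2.3.** Theorem 2.2(a) is contained in Proposition 4.2.

PROOF OF THEOREM 2.2(b). Let $c=0$, and suppose that $\delta>p$. By Theorem 2.1(d), $u^D$ solves the linear equation, so it is a Gaussian field. Being nonnegative, it is deterministic. Then $\dot W$ is deterministic in $D$, which is absurd. Hence $\delta=p$ for $c=0$.

Put $\nu=c^{H/2}=c^{1/(p+1)}$. The drift $\nu^{p+1}y^{-p}$ is jointly convex in $(\nu,y)$. So a convex combination of solutions is a supersolution for the combined parameter and the combined forcing. By Lemma 3.1, $\mathcal U$ is jointly convex in $(\nu,f)$.

Gaussian measures are log-concave [2]: for Borel sets $A,B$ and $0<\theta<1$, the inner measure of $\theta A+(1-\theta)B$ is at least $\mathbb P(A)^\theta\mathbb P(B)^{1-\theta}$. It follows that $\log q(\epsilon)$ is concave in $\nu$. Dividing by $\log\epsilon$ and letting $\epsilon\to0$ shows that $\delta$ is convex in $\nu$.

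By Proposition 4.2, $\delta$ is finite and has its strict minimum $p$ at $\nu=0$. A convex function on $[0,\infty)$ with these properties is continuous, strictly increasing and unbounded. $\square$

PROOF OF THEOREM 2.2(c). Let $d=\beta=1$, $\psi=0$ and $\delta'=2+\sqrt{1+8c}$. The law of the Bessel bridge of dimension $\delta'$ from $0$ to $0$ is invariant for $u^D$; see [13, 14] or [3], Proposition 3.3. Take $\bar u$ with this law, independent of the noise. The marginal density of the bridge gives

$$\mathbb P\big(u^D_1(\tfrac12)\le\epsilon\big)\asymp\epsilon^{\delta'}.$$

Choose $\chi$ with $\chi(1,\frac12)=1$, and $n$ with $\mathbb P(\|\bar u\|_\infty\le n)\ge\frac12$. By (7.1) and Hölder's inequality, $q(\epsilon)\le C_\alpha\epsilon^{\alpha\delta'}$ for every $\alpha<1$. Hence $\delta\ge\delta'$.

Conversely, let $h\in(0,1)$ and $s=1-h$. Let $V$ be the supremum of $u^s$ on $[s,1]\times\{0,1\}$, so that $\mathbb EV\le C$. Apply Lemma 3.1 in $D$ with the caloric function

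$$\theta=V\big(e^{-x/(2h)}+e^{-(1-x)/(2h)}\big)e^{(t-s)/(8h^2)}.$$

This gives $u^s_1(\frac12)\le u^D_1(\frac12)+2Ve^{-1/(8h)}$. Therefore

$$C^{-1}\epsilon^{\delta'}\le q(2\epsilon h^{-1/4})+C\epsilon^{-1}e^{-1/(8h)}.$$

Take $h=\epsilon^\alpha$, let $\epsilon\to0$, and then let $\alpha\to0$. We obtain $\delta'\ge\delta$. $\square$

PROOF OF COROLLARY 2.3. For any constant $A$, there is a function $\psi_A\in C_c^\infty(\mathbb R^d)$ equal to $-Ax_1^2$ on $D$. It satisfies (2.1), and $\mathcal L\psi_A=A$ on $D$.

Suppose that $\alpha>p$. For every $c'$ there is $A$ such that $cy^{-\alpha}\ge c'y^{-p}-A$ for all $y>0$. By Lemma 3.1, the solution dominates that of (2.2) with $c'$ and $\psi-\psi_A$. For large $c'$, the latter has no zeros.

Suppose that $\alpha<p$. For every $c'>0$ there is $A$ such that $0\le cy^{-\alpha}\le c'y^{-p}+A$. So the solution lies above the reflected solution, and below the solution of (2.2) with $c'$ and $\psi+\psi_A$. Apply Theorem 2.1 to both, and let $c'\to0$. The conclusion follows because $\delta(c')\to p$. $\square$
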